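\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Pa}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\emm}{\mathfrak{m}}
\newcommand{\cH}{\check{H}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\spec}{spec}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{rems}{\par\medskip\noindent{\bf Remarks}\ }{\par\medskip}
\newenvironment{theoremon}{\par\medskip\noindent{\bf Theorem}\ \it}{\par\medskip}
\newenvironment{proof}{\par\noindent{\bf Proof}\ }{\mbox{}\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Fano varieties with infinite Brauer group}
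\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Brauer group of a smooth Fano variety over an algebraically closed field $k$ of characteristic $p$ need not be finite. For all $p$ and $n$ we construct Fano varieties of Picard number one whose Brauer group contains the group $W_n(k)$ of Witt vectors. This determines the abelian $p$-groups which can be embedded into the Brauer group of a Fano variety. It also shows that the Witt vector cohomology of a Fano variety need not be finitely generated.

\centerline{MSC (2020) 14F22, 14J45, 14G17, 14F30}
\end{abstract}

\section*{Introduction}

A Fano variety is a smooth projective geometrically connected variety with ample anticanonical bundle. Over the complex numbers, Kodaira's vanishing theorem identifies the Brauer group of a Fano variety $X$ with the torsion subgroup of $H^3(X,\Z)$. It is therefore finite, and it is difficult to make it nonzero at all. The first such examples, with Brauer group $\Z/2$, were found by Ottem and Rennemo \cite{OR}.

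Over an algebraically closed field $k$ of characteristic $p$, Fano varieties are still rationally chain connected, \cite{Ko} V.2.13. Gounelas and Javanpeykar deduce from this that $\Br(X)$ is killed by some positive integer, \cite{GJ} Proposition 4.2. Hence its prime-to-$p$ part is finite. So is its $p$-part if $H^2(X,\Oh)=0$, and this covers the Fano varieties of dimension at most three \cite{SB}, \cite{Jo}. Rational chain connectedness alone does not give finiteness: the Brauer group of a supersingular K3 surface is the additive group of $k$ by \cite{Ar}, and such a surface can be unirational. For Fano varieties themselves the finiteness problem has, to our knowledge, remained open.

We solve it in the negative in every characteristic. Write $W_n(k)$ for the additive group of Witt vectors of length $n$.

\begin{theoremon}
Let $q=p^n$ with $p$ prime and $n\ge 1$. For every $m\ge (q-1)(3q^2-1)-1$ there is a Fano variety $X$ of dimension $m$ over a finite field $\kappa$ of characteristic $p$ with the following properties. For each algebraically closed field $k\supset\kappa$ we have $\Pic(X_k)\cong\Z$, and $\Br(X_k)$ is killed by $q$ and contains a subgroup isomorphic to $W_n(k)^m$.
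\end{theoremon}

For instance, in characteristic two there are Fano varieties with infinite Brauer group in all dimensions $m\ge 10$. The theorem shows that the result of Gounelas and Javanpeykar is the best possible one at $p$: an abelian $p$-group embeds into the Brauer group of a Fano variety over $k$ if and only if it has finite exponent and its cardinality is at most that of $k$. A second consequence concerns Witt vector cohomology. Esnault \cite{Es} proved that $H^i(X,W\Oh)\otimes\Q=0$ for $i>0$ on every Fano variety. On our varieties the torsion module $H^2(X_k,W\Oh)$ is not finitely generated.

The Brauer classes come from affine space. In characteristic $p$ the group $\Br(\A^d)$ is very large for $d\ge 2$, cf.\ \cite{KOS}. It contains cyclic algebras $(w,y)$ of degree $q$, where $y$ is a coordinate function and $w$ is a Witt vector of polynomials vanishing along $y=0$. Such an algebra splits as soon as $y$ becomes a $q$-th power. We add a divisor at infinity along which $y$ is a $q$-th power up to an error of high order. If this order is large in comparison with the poles of $w$, the algebra does not ramify there.

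The first section constructs this partial compactification $B$ of $\A^d$. It is a purely inseparable quotient of the complement of a point in $\Pa^d$. Its canonical class differs from that of $\Pa^d$ by an amount which does not depend on $d$. In the second section we estimate the norms from Artin--Schreier--Witt extensions and obtain an embedding of $W_n(k)^{d-1}$ into $\Br(B)$.

The variety $B$ is not proper, and in the third section we pass to a smooth hypersurface $X$ which avoids the missing point. Its degree is again independent of $d$, so that $X$ is Fano for large $d$. It remains to see that our classes survive on $X$. For this we compare the Amitsur complexes of the inseparable coverings of $B$ and of $X$. In degrees at most two they involve only polynomials of bounded degree, and they coincide once the degree of $X$ exceeds this bound.

The closest earlier work is that of Waldron and Witaszek \cite{WW}, who use a quotient by a foliation in characteristic two to construct an irregular smooth Fano fourfold. Fano varieties which violate Kodaira vanishing were found before by Lauritzen and Rao \cite{LR} and by Totaro \cite{To}, and Fano varieties which are not Hodge--Witt by Joshi and Rajan \cite{JR}. A quotient of projective space by a vector field with $p$-th powers among its coefficients appears in Hirokado's paper \cite{Hi}. Avoiding the bad locus of a quotient by means of hypersurfaces is the method of Godeaux and Serre \cite{Se1}. For $n=1$ our classes are attached to differential forms. The arithmetic of such classes is studied by Valloni \cite{Va} and by Bernasconi and Valloni \cite{BV}.

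\section{An infinitesimal quotient of projective space}

Here we construct the variety $B$ and describe its divisor at infinity.

Let $k$ be any field of characteristic $p$. Fix integers $n\ge 1$ and $d\ge 4$ and set
\[
q=p^n\;,\qquad r=q^2\;,\qquad e=r-1\;.
\]
Consider $S=k[x_0,\ldots,x_d]$ with its usual grading and put $x_{-1}=0$. Define a homomorphism of $k$-algebras
\[
\sigma:S\longrightarrow S[\tau]/(\tau^q)\quad\mbox{by}\quad \sigma(x_i)=x_i+\tau x_{i-1}^r\;.
\]
It respects degrees if $\tau$ is given the degree $-e$. We have $\sigma(f)\equiv f \bmod \tau$ for all $f$. Hence $\sigma$ extends to all localizations of $S$, and $\sigma(f^q)=f^q$. We call $f$ invariant if $\sigma(f)=f$.

Since $x_{i-1}^r$ is invariant, applying $\sigma$ twice, with parameters $\tau$ and $\tau'$, is the same as applying it once with parameter $\tau+\tau'$. In other words, $\sigma$ is an action of the group scheme $\alpha_q$. Writing $\sigma(f)=\sum_{j<q}\partial_j(f)\tau^j$, this means that
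\begin{equation}\label{eq:1}
\partial_l\partial_j=\binom{j+l}{j}\partial_{j+l}\quad\mbox{if } j+l<q\;,\qquad \partial_l\partial_j=0\quad\mbox{if } j+l\ge q\;.
\end{equation}
The operator $\partial_j$ raises degrees by $je$.

The invariants form a graded subring $R$ of $S$ which contains $k[x_0^q,\ldots,x_d^q]$. Therefore $R$ is finitely generated, and the morphism $\pi:\Pa^d\to\Proj R$ is finite and a homeomorphism. Let $o$ be the point $(0:\ldots:0:1)$ and consider the open subschemes
\[
P=\Pa^d\setminus\{o\}\quad\mbox{and}\quad B=\pi(P)\subset\Proj R\;.
\]
These constructions commute with extension of the field $k$.

For $0\le i\le d-1$ set
\[
t_i=\frac{x_{i+1}}{x_i^r}\;,\qquad h_i=x_i-x_{i-1}^r t_i\;,\qquad s_i=h_i^e\,t_i\;.
\]
These elements are homogeneous of degrees $-e$, $1$ and $0$, and they satisfy
\begin{equation}\label{eq:2}
\sigma(t_i)=t_i+\tau\;,\qquad \sigma(h_i)=h_i\;,\qquad \sigma(s_i)=s_i+h_i^e\tau\;.
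\end{equation}
Let $V_i\subset P$ be the affine open subset where $x_i$ and $h_i$ do not vanish. If $x_i$ is the first nonzero coordinate of a point of $P$, then $i\le d-1$ and $h_i=x_i$ at this point. Hence the $V_i$ cover $P$. Set $A_i=\Gamma(V_i,\Oh)$ and $C_i=\Gamma(\pi(V_i),\Oh)$. Thus $C_i$ is the ring of invariants in $A_i$.

\begin{lemma}\label{t1}
The $C_i$-module $A_i$ is free with basis $1,s_i,\ldots,s_i^{q-1}$, and $s_i^q$ lies in $C_i$.
\end{lemma}

\begin{proof}
We omit the index $i$. For $f\ne 0$ in $A$ let $j=j(f)$ be the degree of $\sigma(f)$ in $\tau$. By (\ref{eq:1}) the element $\partial_j f$ is invariant, so that $c=h^{-je}\partial_jf$ lies in $C$. By (\ref{eq:2}) the element $f'=f-cs^j$ is either zero or satisfies $j(f')<j$. By induction the $s^j$ with $j<q$ generate $A$. They are linearly independent because $j(cs^l)=l$ for $c\neq 0$ in $C$ and $l<q$. Finally, $s^q$ is invariant like every $q$-th power.
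\end{proof}

The quotients $h_i/h_j$ are invariant units on $V_i\cap V_j$. Hence the modules $C_ih_i$ glue to a line bundle $H$ on $B$ with $\pi^*H=\Oh_P(1)$. The elements of $R_\nu$ define sections of $H^\nu$. Let $D\subset B$ be the zero scheme of the section $x_0\in R_1$. On $V_0=\{x_0\ne0\}$ we have the coordinates $u_l=x_l/x_0$, and we set
\[
y=u_1^q\quad\mbox{and}\quad z_l=u_l-u_1u_{l-1}^r\quad\mbox{for } 2\le l\le d\;.
\]

\begin{prop}\label{t2}
{\bf a} The morphism $\pi:P\to B$ is finite and locally free of degree $q$, and $B$ is smooth over $k$.\\
{\bf b} The divisor $D$ is integral and $B\setminus D=\spec k[y,z_2,\ldots,z_d]\cong\A^d$. The group $\Pic(B)$ is generated by $H$, and $\pi^*:\Pic(B)\to\Pic(P)=\Z$ is an isomorphism.\\
{\bf c} For every $\nu$ the operator $\partial_{q-1}$ induces a surjection of $\Oh_B$-modules
\[
\delta:\pi_*\Oh_P(\nu)\longrightarrow H^{\nu+e(q-1)}\;.
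\]
{\bf d} We have $\omega_B\cong H^{-d-1+e(q-1)}$.
\end{prop}

\begin{proof}
{\bf a} The first assertion is lemma \ref{t1}. The second follows because geometric regularity descends along faithfully flat morphisms.\\
{\bf b} The inverse image of $D$ in $P$ is an open subscheme of a hyperplane. It is integral and faithfully flat over $D$, so $D$ is integral. We have $h_0=x_0$ and $s_0=u_1$. The formula $\sigma(u_l)=u_l+\tau x_0^eu_{l-1}^r$ for $l\ge1$ shows that the $z_l$ are invariant. Moreover $A_0=k[u_1,z_2,\ldots,z_d]$. Hence $1,u_1,\ldots,u_1^{q-1}$ is a basis of $A_0$ both over $C_0$ and over its subring $k[y,z_2,\ldots,z_d]$, and these two rings are equal. As $B$ is smooth and $\Pic(\A^d)=0$, the class $H$ of $D$ generates $\Pic(B)$. Its pullback generates $\Pic(P)=\Z$.\\
{\bf c} The operator $\partial_{q-1}$ is linear over the invariants. By (\ref{eq:2}) it sends $s_i^jh_i^\nu$ to zero for $j<q-1$ and to $h_i^{\nu+e(q-1)}$ for $j=q-1$.\\
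{\bf d} Take $\nu=0$ in {\bf c}. For $0\le j,l<q$ the section $\delta(s_i^{j+l})$ is a local generator if $j+l=q-1$, and it is zero otherwise. Thus $(f,f')\mapsto\delta(ff')$ is a perfect pairing on $\pi_*\Oh_P$ with values in $H^{e(q-1)}$. Duality for the finite flat morphism $\pi$ gives isomorphisms of $\pi_*\Oh_P$-modules
\[
\pi_*\omega_P\cong\underline{\mathrm{Hom}}(\pi_*\Oh_P,\omega_B)\cong\pi_*\Oh_P\otimes\omega_B\otimes H^{-e(q-1)}\;.
\]
Hence $\pi^*\omega_B\cong\Oh_P(-d-1+e(q-1))$, and we conclude by {\bf b}.
\end{proof}

Let $v_D$ be the valuation of $k(B)$ defined by $D$. The next lemma says that $y$ is very close to a $q$-th power at $D$.

\begin{lemma}\label{t3}
The function $\varpi=x_0/h_1$ is a uniformizer for $v_D$, and we have
\[
v_D(\varpi^qy-1)\ge q^3\quad\mbox{and}\quad v_D(yz_l)\ge-(q^2+q+1)\quad\mbox{for } 2\le l\le d\;.
\]
\end{lemma}

\begin{proof}
The generic point of $D$ lies in $\pi(V_1)$, where $h_1$ generates $H$. Hence $\varpi$ is a local equation for $D$. From $x_1=h_1+x_0^rt_1=h_1(1+\varpi^rs_1)$ we get
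\[
\varpi^qy=(x_1/h_1)^q=1+\varpi^{qr}s_1^q\;.
\]
Since $s_1^q\in C_1$, this gives the first inequality and also $v_D(y)=-q$. The polynomial $x_0^{r+1}z_l=x_lx_0^r-x_1x_{l-1}^r$ is invariant of degree $r+1$. Dividing it by $h_1^{r+1}$ we see that $\varpi^{r+1}z_l\in C_1$. Thus $v_D(z_l)\ge-(q^2+1)$.
\end{proof}

\section{Unramified cyclic algebras}

We now construct a large subgroup of $\Br(B)$. Throughout, $\Br(T)$ denotes $H^2(T,\Gm)$, which is the same for the \'etale and the flat topology. For a morphism $T'\to T$ we write $\Br(T'/T)$ for the kernel of $\Br(T)\to\Br(T')$.

Let us recall some facts on cyclic algebras, cf.\ \cite{Se2} Ch.\ X and XIV. Let $A$ be an $\F_p$-algebra and let $F$ be the Frobenius endomorphism of $W_n$. For $w=(w_0,\ldots,w_{n-1})$ in $W_n(A)$, the equation $F\xi-\xi=w$ defines a Galois $A$-algebra $E_w$ with group $\Z/q$. Together with a unit $a$ of $A$ it gives a cyclic algebra, whose class we denote by $(w,a)\in\Br(A)$. This symbol is functorial in $A$, additive in $w$ and multiplicative in $a$. In particular $(w,a^q)=0$. If $A$ is a field, then $(w,a)$ vanishes if and only if $a$ is a norm from $E_w$.

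The following estimate is a weak form of a result of Kato \cite{Ka} on Swan conductors. It has an elementary proof.

\begin{lemma}\label{t4}
Let $L$ be a field of characteristic $p$ which is henselian for a discrete valuation $v$. For $w\in W_n(L)$ set
\[
\|w\|=\max\{0,\,-v(w_0),\,-v(w_1)/p,\,\ldots,\,-v(w_{n-1})/p^{n-1}\}\;.
\]
{\bf a} We have $\|w+w'\|\le\max\{\|w\|,\|w'\|\}$ and $\|Fw\|=p\|w\|$.\\
{\bf b} If $v(a-1)>(q-1)\|w\|$, then $(w,a)=0$ in $\Br(L)$.
\end{lemma}

\begin{proof}
{\bf a} The $j$-th component of $w+w'$ is a polynomial with integer coefficients in the $w_i$ and $w'_i$. It is homogeneous of weight $p^j$ if $w_i$ and $w_i'$ have weight $p^i$. This gives the inequality, and the formula for $Fw$ is clear. Both remain true over an algebraic closure $\overline{L}$ with the extension of $v$.\\
{\bf b} Set $\rho=\|w\|$. The algebra $E_w=L[\xi_0,\ldots,\xi_{n-1}]$ is a tower of $n$ Artin--Schreier extensions, in which $\xi_j$ is a root of $\xi_j^p-\xi_j=\gamma_j$ for some $\gamma_j\in L[\xi_0,\ldots,\xi_{j-1}]$. The trace of $\xi_j^{p-1}$ in this step is $\sum_{i\in\F_p}(\xi_j+i)^{p-1}=-1$. Hence
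\[
\theta=(-1)^n(\xi_0\cdots\xi_{n-1})^{p-1}
\]
has trace $1$ over $L$.

By {\bf a}, every solution $\xi\in W_n(\overline{L})$ of $F\xi=w+\xi$ satisfies $p\|\xi\|\le\max\{\rho,\|\xi\|\}$ and hence $\|\xi\|\le\rho/p$. It follows that each of the $q$ images of $\theta$ in $\overline{L}$ has valuation at least
\[
-(p-1)(1+p+\cdots+p^{n-1})\rho/p=-(q-1)\rho/p\;.
\]
For $\lambda\in L$ we therefore have
\[
N_{E_w/L}(1+\lambda\theta)=1+\lambda+\sum_{i=2}^q\varepsilon_i\lambda^i\quad\mbox{with}\quad v(\varepsilon_i)\ge-i(q-1)\rho/p\ge-(i-1)(q-1)\rho\;.
\]
Write $a=1+\alpha$ and substitute $\lambda=\alpha\mu$. The norm equals $a$ if
\[
\mu+\sum_{i=2}^q\varepsilon_i\alpha^{i-1}\mu^i=1\;.
\]
Since $v(\alpha)>(q-1)\rho$, all coefficients $\varepsilon_i\alpha^{i-1}$ have positive valuation. By Hensel's lemma there is a solution $\mu$ in $L$. Thus $a$ is a norm from $E_w$.
\end{proof}

Let $[f]=(f,0,\ldots,0)$ denote the Teichm\"uller representative. For $c=(c_2,\ldots,c_d)$ in $W_n(k)^{d-1}$ we define
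\[
w(c)=\sum_{l=2}^dc_l\,[yz_l]\in W_n(C_0)\quad\mbox{and}\quad\beta(c)=(w(c),y)\in\Br(k(B))\;.
\]
If $c_l=(c_{l,0},\ldots,c_{l,n-1})$, the $j$-th component of $c_l[yz_l]$ is $c_{l,j}(yz_l)^{p^j}$. The map $\beta$ is a homomorphism, and it is compatible with extension of the field $k$. As $B$ is regular and integral, $\Br(B)$ is a subgroup of $\Br(k(B))$.

\begin{theorem}\label{t5}
The map $\beta$ is an injection of $W_n(k)^{d-1}$ into $\Br(P/B)$.
\end{theorem}

\begin{proof}
We begin by showing that $\beta(c)$ lies in $\Br(B)$. By the purity theorem, \cite{Ce} Theorem 1.2, the group $\Br(B)$ is the intersection of the groups $\Br(\Oh_{B,b})$ for the points $b$ of codimension one. Fix such a point and let $L$ be the quotient field of the henselization of $\Oh_{B,b}$. A class in $\Br(k(B))$ which vanishes in $\Br(L)$ lies in $\Br(\Oh_{B,b})$. Namely, the obstruction lies in $H^3_b(\spec\Oh_{B,b},\Gm)$, and this group is unchanged by henselization, \cite{Mi} III.1.28. There are three cases.

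If $b\in\A^d$ and $y$ is a unit at $b$, the symbol $(w(c),y)$ is defined over $\Oh_{B,b}$.

If $b\in\A^d$ and $y$ vanishes at $b$, then $w(c)$ is regular at $b$ with reduction zero. Hence $E_{w(c)}$ splits over the henselization, and $\beta(c)$ vanishes in $\Br(L)$.

If $b$ is the generic point of $D$, then $\|w(c)\|\le q^2+q+1$ by lemma \ref{t3} and lemma \ref{t4} {\bf a}. Using lemma \ref{t3} again we find
\[
v_D(\varpi^qy-1)\ge q^3>(q-1)(q^2+q+1)\ge(q-1)\|w(c)\|\;.
\]
By lemma \ref{t4} {\bf b} the class $\beta(c)=(w(c),\varpi^qy)$ vanishes in $\Br(L)$.

Thus $\beta(c)\in\Br(B)$. Its pullback to $P$ is zero, because $y=u_1^q$ in $k(P)$ and $\Br(P)$ injects into $\Br(k(P))$.

For the injectivity we may assume that $k$ is algebraically closed. Set $T_l=yz_l$ and $K=k(T_2,\ldots,T_d)$. Then $k(B)=K(y)$ is a rational function field over $K$, and $w(c)$ lies in $W_n(K)$.

{\bf Claim} For $c\ne0$ the equation $F\xi-\xi=w(c)$ has no solution in $W_n(K)$.

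Granting this, $E_{w(c)}$ is a product of copies of a field $K'$ with $[K':K]>1$. The $y$-adic valuation of a norm from $K'(y)$ to $K(y)$ is divisible by $[K':K]$. Hence $y$ is not a norm, and $\beta(c)\neq0$.

To prove the claim, suppose that $\xi$ is a solution. Let $j$ be minimal such that some $c_{l,j}$ is nonzero. The first $j$ components of $w(c)$ vanish, and the next one is $\lambda^{p^j}$ for the nonzero linear form $\lambda=\sum_lc_{l,j}^{1/p^j}T_l$. The image of $\xi$ in $W_j(K)$ is fixed by $F$, so it lies in $W_j(\F_p)$. After subtracting an element of $W_n(\F_p)$ from $\xi$ we may assume that this image is zero. Then $\xi_j^p-\xi_j=\lambda^{p^j}$. Setting $\eta=\xi_j-\sum_{i<j}\lambda^{p^i}$ we get $\eta^p-\eta=\lambda$. This is impossible, since $\lambda$ has a simple pole along the hyperplane at infinity of $\spec k[T_2,\ldots,T_d]$.
\end{proof}

\section{Hypersurfaces in $B$ and their Brauer groups}

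It remains to transfer the classes $\beta(c)$ to a Fano variety. We fix the degree
\[
N=2q^2(q-1)\;.
\]
Only the following three properties of $N$ will be used:
\begin{equation}\label{eq:3}
q\mid N\;,\qquad N-e(q-1)\ge 2q-1\;,\qquad N>2e(q-1)\;.
\end{equation}
Let us call $g\in R_N$ admissible if $g(o)\ne0$ and if the zero scheme of $g\in\Gamma(B,H^N)$ is smooth.

\begin{lemma}\label{t6}
If $k$ is algebraically closed, a general element of $R_N$ is admissible.
\end{lemma}

\begin{proof}
Since $x_d^N\in R_N$, a general $g$ does not vanish at $o$. Let $b$ be a closed point of $B$ and let $x$ be the point of $P$ above it. The local ring $\Oh_{P,x}/\emm_b\Oh_{P,x}$ has length $q$. Hence $\emm_x^q\subset\emm_b\Oh_{P,x}$ and $\emm_x^{2q}\subset\emm_b^2\Oh_{P,x}$. Set $\nu=N-e(q-1)$. As $\nu\ge 2q-1$, the space $S_\nu$ surjects onto $\Oh_P(\nu)\otimes\Oh_{P,x}/\emm_x^{2q}$ and therefore onto $\pi_*\Oh_P(\nu)\otimes\Oh_{B,b}/\emm_b^2$. By (\ref{eq:1}) we have $\partial_{q-1}(S_\nu)\subset R_N$. Proposition \ref{t2} {\bf c} now shows that
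\[
R_N\longrightarrow H^N\otimes\Oh_{B,b}/\emm_b^2
\]
is surjective. Its kernel consists of the $g$ whose divisor is singular at $b$, and it has codimension $d+1$. Since $\dim B=d$, the union of these kernels is not dense in $R_N$.
\end{proof}

For admissible $g$ let $X\subset B$ be its zero scheme, and let $Y=\pi^{-1}(X)$. Then $Y$ is the hypersurface $g=0$ in $\Pa^d$, which may be singular. Consequently $X=\pi(Y)$ is closed in $\Proj R$ and geometrically connected. Thus $X$ is a smooth projective variety of dimension $d-1$. The bundle $H|_X$ is ample because its pullback along the finite surjection $Y\to X$ is $\Oh_Y(1)$.

\begin{theorem}\label{t7}
Assume that $k$ is algebraically closed and that $g$ is admissible.\\
{\bf a} The group $\Pic(X)$ is infinite cyclic with generator $H|_X$.\\
{\bf b} The restriction map $\Br(P/B)\to\Br(X)$ is injective.
\end{theorem}

\begin{proof}
For a finite locally free surjection $T'\to T$ let $T'_i$ be the $(i+1)$-fold fibre product of $T'$ over $T$. Write $\cH^*(T'/T,\Gm)$ and $\cH^*(T'/T,\Pic)$ for the cohomology of the cosimplicial groups $\Gamma(T'_i,\Oh)^\times$ and $\Pic(T'_i)$. The \v{C}ech spectral sequence, \cite{Mi} III.2.7, gives the exact sequence of Chase and Rosenberg \cite{CR}
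\begin{equation}\label{eq:4}
\begin{split}
0\to\cH^1(T'/T,\Gm)&\to\Pic(T)\to\cH^0(T'/T,\Pic)\\
&\to\cH^2(T'/T,\Gm)\to\Br(T'/T)\to\cH^1(T'/T,\Pic)\;.
\end{split}
\end{equation}
It is functorial in the covering. We compare these sequences for $P\to B$ and for $Y\to X$.

Let us describe the schemes $P_i$. Consider the homomorphism $f\otimes f'\mapsto f\sigma(f')$ from $A_l\otimes_{C_l}A_l$ to $\bigoplus_{j<q}A_l(h_l^e\tau)^j$. It sends $1\otimes s_l-s_l\otimes1$ to $h_l^e\tau$, so by lemma \ref{t1} it is an isomorphism. Its definition does not depend on the chart. Hence, if $\mathrm{pr}$ denotes the projection to the first factor, we have $\mathrm{pr}_*\Oh_{P_1}=\bigoplus_{j<q}\Oh_P(je)\tau^j$. Now $P_i$ is the $i$-fold fibre product of $P_1$ over $P$. It follows that
\begin{equation}\label{eq:5}
\mathrm{pr}_*\Oh_{P_i}=\bigoplus_{0\le j_1,\ldots,j_i<q}\Oh_P\bigl(e(j_1+\cdots+j_i)\bigr)\,\tau_1^{j_1}\cdots\tau_i^{j_i}\;,
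\end{equation}
where $\tau_1^q=\cdots=\tau_i^q=0$. The terms of positive degree in the $\tau$'s form the ideal of the diagonal $P\subset P_i$. It is nilpotent, and the successive quotients of its powers are direct sums of bundles $\Oh_P(\nu)$. Since $Y_i=P_i\times_BX=\mathrm{pr}^{-1}(Y)$, the same description holds with $Y$ in place of $P$.

Because $d\ge4$, we have for all $\nu$
\[
H^0(P,\Oh(\nu))=S_\nu\;,\quad H^0(Y,\Oh(\nu))=(S/gS)_\nu\;,\quad H^1(P,\Oh(\nu))=H^1(Y,\Oh(\nu))=0\;.
\]
Moreover $\Pic(Y)$ is freely generated by $\Oh_Y(1)$. This is Grothendieck's Lefschetz theorem, \cite{SGA2} XII, Corollaire 3.7, which holds for every complete intersection of dimension at least three, whatever its singularities.

The vanishing of $H^1$ implies that the restrictions to the diagonal $\Pic(P_i)\to\Pic(P)$ and $\Pic(Y_i)\to\Pic(Y)$ are injective. Each projection provides a section. Hence both cosimplicial groups are constant with value $\Z$. For both coverings we therefore have $\cH^0(\Pic)=\Z$ and $\cH^1(\Pic)=0$. The generator $\Oh(1)$ of $\cH^0(\Pic)$ is the image of $H$. So (\ref{eq:4}) gives isomorphisms
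\[
\cH^2(P/B,\Gm)\cong\Br(P/B)\quad\mbox{and}\quad\cH^2(Y/X,\Gm)\cong\Br(Y/X)
\]
which are compatible with restriction.

For $i\le2$ all twists in (\ref{eq:5}) are at most $2e(q-1)$. By (\ref{eq:3}) they are smaller than the degree of $g$. Hence the ring homomorphism $\Gamma(P_i,\Oh)\to\Gamma(Y_i,\Oh)$ is an isomorphism for $i\le2$, and the two complexes of units agree in these degrees. It follows that
\[
\cH^i(P/B,\Gm)\longrightarrow\cH^i(Y/X,\Gm)
\]
is bijective for $i=1$ and injective for $i=2$. The second statement gives {\bf b}. By proposition \ref{t2} {\bf b} and (\ref{eq:4}) we have $\cH^1(P/B,\Gm)=0$. The first statement therefore shows that $\Pic(X)\to\Pic(Y)$ is injective, which gives {\bf a}.
\end{proof}

There is also an upper bound for the Brauer group of $X$.

\begin{prop}\label{t8}
In the situation of theorem \ref{t7} the group $\Br(X)$ is killed by $q$.
\end{prop}

\begin{proof}
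We use the following theorem of \v{C}esnavi\v{c}ius and Scholze, \cite{CS} Theorem 1.1.3: for a noetherian local complete intersection ring of dimension at least four, every torsion Brauer class on the punctured spectrum extends over the closed point. It applies to $\Lambda=k[[x_0,\ldots,x_d]]/(g)$. As $\Lambda$ is strictly henselian, its punctured spectrum $U$ has no nonzero torsion Brauer classes. The group $\Br(X)$ is torsion, so it maps to zero under $U\to Y\to X$.

The scheme $Y$ is homeomorphic to $X$ and hence irreducible. Let $M$ be the residue field of its generic point $(a_0:\ldots:a_d)$. The substitution $x_i\mapsto a_it$ defines a morphism $\spec M((t))\to U$ lying over this point. Since $\Br(M)\to\Br(M((t)))$ is injective, every class in $\Br(X)\subset\Br(k(X))$ is split by $M$. The degree $[M:k(X)]$ divides the degree $q$ of $Y\to X$, and the assertion follows.
\end{proof}

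We can now prove the theorem of the introduction, in a form which includes fields that are not algebraically closed.

\begin{theorem}\label{t9}
For $q=p^n$ and $m\ge(q-1)(3q^2-1)-1$ there is a Fano variety $X$ of dimension $m$ over a finite field $\kappa$ of characteristic $p$ such that the following hold.\\
{\bf a} For every field $K\supset\kappa$ there is an injection $W_n(K)^m\to\Br(X_K)$, functorial in $K$.\\
{\bf b} If $k\supset\kappa$ is algebraically closed, then $\Pic(X_k)\cong\Z$ and $\Br(X_k)$ has exponent $q$.
\end{theorem}

\begin{proof}
Set $d=m+1$. By lemma \ref{t6} there is an admissible $g$ over $\overline{\F}_p$. It is defined over a finite field $\kappa$, and it is admissible over every extension of $\kappa$. Let $X$ be its zero scheme. By proposition \ref{t2} {\bf d} and adjunction we have $\omega_X^{-1}\cong H^\iota|_X$ with
\[
\iota=d+1-e(q-1)-N=m+2-(q-1)(3q^2-1)\ge1\;.
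\]
Thus $X$ is a Fano variety. The map in {\bf a} is $c\mapsto\beta(c)|_{X_K}$. For algebraically closed $K$ it is injective by theorems \ref{t5} and \ref{t7} {\bf b}. The general case follows by functoriality, since $W_n(K)\subset W_n(\overline{K})$. Assertion {\bf b} follows from {\bf a}, theorem \ref{t7} {\bf a} and proposition \ref{t8}.
\end{proof}

\begin{cor}\label{t10}
Let $k$ be an algebraically closed field of characteristic $p$. For an abelian $p$-group $G$ the following conditions are equivalent:\\
a) $G$ embeds into the Brauer group of a Fano variety over $k$.\\
b) $G$ embeds into the Brauer group of a Fano variety over $k$ with Picard group $\Z$.\\
c) $G$ has finite exponent, and its cardinality is at most that of $k$.
\end{cor}

\begin{proof}
Clearly b) implies a). A Fano variety $X$ is rationally chain connected, and the Brauer group of a smooth projective rationally chain connected variety over $k$ has finite exponent, \cite{GJ} Proposition 4.2. Besides, $\Br(X)$ is a subgroup of $\Br(k(X))$, whose cardinality is at most that of $k$. Hence a) implies c). If c) holds and $p^nG=0$, then $G$ is a direct sum of cyclic groups by Pr\"ufer's theorem. The $\Z/p^n$-module $W_n(k)$ is free, and its rank $\dim_{\F_p}k$ is the cardinality of $k$. Thus $G$ embeds into $W_n(k)$, and b) follows from theorem \ref{t9}.
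\end{proof}

\begin{cor}\label{t11}
Let $X$ be as in theorem \ref{t9} and let $k\supset\kappa$ be algebraically closed. Then the $W(k)$-module $H^2(X_k,W\Oh)$ is not finitely generated, and the differential $H^2(X_k,W\Oh)\to H^2(X_k,W\Omega^1)$ of the slope spectral sequence is nonzero.
\end{cor}

\begin{proof}
We use the following description of the $p$-primary part of the Brauer group of a smooth proper variety over $k$, see \cite{IR} IV.3 and \cite{Ya}. Modulo its maximal divisible subgroup, it is an extension of a finite group by the group of $k$-points of a connected unipotent group. The dimension of this unipotent group is the domino number $T^{0,2}$. This number vanishes if $H^2(W\Oh)$ is finitely generated, and also if the differential to $H^2(W\Omega^1)$ is zero. Since $\Br(X_k)$ is infinite and of exponent $q$, we have $T^{0,2}>0$.
\end{proof}

\begin{rems}
{\bf a} Every connected commutative unipotent algebraic group $G$ over an algebraically closed field $k$ of characteristic $p$ is a subgroup of a product of Witt groups, \cite{Se3} Ch.\ VII, \S\,2. By theorem \ref{t9} there is therefore a Fano variety $X$ over $k$ with injections $G(K)\to\Br(X_K)$ which are functorial in the field $K\supset k$.\\
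{\bf b} In \cite{GJ} Remark 4.3 it is stated that the Brauer group of a smooth projective rationally chain connected variety over $\overline{\F}_p$ is finite. The unirational supersingular K3 surfaces already show that this has to be read as a statement over finite fields. For the Fano varieties of theorem \ref{t9} and a finite field $K\supset\kappa$, the group $\Br(X_K)$ has at least $|K|^{nm}$ elements. Over $K=\kappa(t)$ even its image in $\Br(X_{\overline{K}})$ is infinite.\\
{\bf c} We have not determined the smallest dimension of a Fano variety with infinite Brauer group. In characteristic two it lies between $4$ and $10$.
\end{rems}

\end{document}
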